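\documentclass[11pt]{article}
\usepackage{fullpage, parskip}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{result}{Result}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}

\title{Must the Ratio Grow with the Depth?\\ A Constant-Factor Approximation for Metric $k$-Hop Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The metric $k$-hop spanning tree problem asks for the cheapest tree in which every point is at most $k$ edges away from a given root. The best published approximation ratios are $O(\log n)$ and $1.52\cdot 9^{k-2}$. We give a deterministic polynomial-time algorithm whose ratio is an absolute constant, with $k$ part of the input and no violation of the hop bound. The algorithm also handles Steiner points, roots with opening costs, and a different hop bound for every client. It yields constant-factor approximations for bounded-diameter Steiner trees and bounded-hop range assignment in every metric. Our starting point is the discounted lookahead rule of Gupta, Moondra, and Singh. We apply an additive form of this rule at every distance scale to obtain a linear relaxation, which we round one level at a time while keeping a small portfolio of partial solutions.
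\end{abstract}

\section{Introduction}\label{sec:intro}

Supply chains and communication networks are often built as trees. Short links keep such a network cheap, but every intermediate stop adds delay and a chance of failure. A planner therefore limits the number of links, or \emph{hops}, between each client and its source, and looks for the cheapest network within this limit. Such problems have been studied since the 1980s (see \cite{BHMNS22}).

The two known approaches for general metrics each have a limitation. The first embeds the metric into a random tree and solves the problem there, which loses the logarithmic distortion of the embedding \cite{AFHKRS05}. The second treats each level of the network as a facility location problem, which loses a constant factor \emph{per level} \cite{KP09}. This paper removes both losses.

\subsection{Hop-Constrained Trees}

In the \emph{$k$-hop Steiner tree} problem, we are given a metric space $(X,d)$ on $n$ points, clients $C\subseteq X$, a root, and an integer $k$. We seek a tree of minimum total length in which each client is at most $k$ edges from the root. The case $C=X$ is the \emph{$k$-hop minimum spanning tree} (MST) problem. Althaus, Funke, Har-Peled, K\"onemann, Ramos, and Skutella \cite{AFHKRS05} gave a randomized $O(\log n)$-approximation for $k$-hop MST in 2005. Kantor and Peleg \cite{KP09} gave a $1.52\cdot 9^{k-2}$-approximation for $k$-hop Steiner tree, which is a constant only when $k$ is fixed. To the best of our knowledge, the following question has remained open since then:

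\begin{center}
{\it Can metric $k$-hop trees be approximated in polynomial time within a factor\\ that depends on neither $n$ nor $k$, without using any extra hops?}
\end{center}

\begin{table}[t]
\centering
\caption{Polynomial-time approximations in arbitrary metrics. All respect the hop bounds exactly.}
\label{tab:results}
\small
\begin{tabular}{|l|c|c|}
\hline
Problem & Reference & Approximation ratio\\ \hline\hline
$k$-hop MST & Althaus et al.\ \cite{AFHKRS05} & $O(\log n)$, randomized\\ \hline
$k$-hop MST and Steiner tree & Kantor and Peleg \cite{KP09} & $1.52\cdot 9^{k-2}$\\ \hline\hline
$k$-hop MST and Steiner tree & \textbf{This work} & $O(1)$\\ \hline
\quad with opening costs and individual hop bounds & \textbf{This work} & $O(1)$\\ \hline
Bounded-diameter MST and Steiner tree & \textbf{This work} & $O(1)$\\ \hline
Bounded-hop range assignment (linear cost) & \textbf{This work} & $O(1)$\\ \hline
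\end{tabular}
\end{table}

\textbf{Results.} We answer this question affirmatively, for a more general problem. In \emph{hop-constrained facility location}, any point may be opened as a root at a given cost, and each client $x$ has its own hop bound $k_x$.

\begin{result}[Constant Factor for All Hop Bounds, Theorem \ref{thm:main}]
There is a deterministic polynomial-time $O(1)$-approximation for metric hop-constrained facility location, and in particular for metric $k$-hop MST and $k$-hop Steiner tree. The hop bounds are part of the input, and the ratio does not depend on them.
\end{result}

This is optimal up to the value of the constant, since metric $2$-hop MST is already MAX-SNP-hard \cite{AP99}. Our constant is very large (roughly $10^{20}$), and we have not tried to reduce it. Two further problems reduce to ours; Table \ref{tab:results} gives a summary.

\begin{result}[Bounded Diameter and Range Assignment, Theorem \ref{thm:applications}]
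In every metric, there are deterministic polynomial-time $O(1)$-approximations for the cheapest Steiner tree of hop-diameter at most $D$, and for the minimum sum of transmission ranges that lets all pairs of points communicate within $D$ hops. The ratios do not depend on $D$.
\end{result}

\subsection{Lookahead and Portfolios}

Gupta, Moondra, and Singh \cite{GMS22} met a similar exponential loss when assigning clients to nested facility sets $F_1\subseteq\dots\subseteq F_l$. Their algorithm \textsc{DiscountedLookahead} reduces it by letting a point $x$ inspect all levels at once and pick the level $t$ minimizing $\gamma^t\, d(x,F_t)$, for a discount parameter $\gamma$. We use an additive form of this rule. If $h(v)$ is the depth of $v$ in an optimal solution, then $x$ picks the vertex $v$ minimizing
\[
h(v)+d(x,v)/\lambda ,
\]
and it does so for every scale $\lambda=1,8,64,\dots$. The minimum falls from at most $h(x)$ to less than $1$ as $\lambda$ grows, and the way it falls splits the hops of $x$ into two kinds.

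Where the minimum barely moves, the optimum crosses many scales with one long edge, and we must count hops exactly. We model this part by an object called a \emph{plan}, in which hops that cross only a few scales are free. Where the minimum falls quickly, the optimum spends many hops per scale, and it suffices to count them up to a constant factor. We reserve these hops for travel on a \emph{backbone}, a cheap nested network that realizes the free hops of the plan. One linear program decides how many hops each client reserves.

Rounding the program to a plan takes $k$ rounds, so we cannot lose a constant factor per round. We therefore do not commit to one partial plan. In the spirit of the \emph{portfolios} of \cite{GMS22}, we keep a short weighted list of partial plans that serves every ball at least as often as the linear program does. We show that this property passes from one level to the next with \emph{no} loss.

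\paragraph{Outline.} Section \ref{sec:related} reviews earlier work, and Section \ref{sec:prelim} defines plans and backbones. Section \ref{sec:reduction} derives Result 1 from them. Section \ref{sec:lp} uses lookahead to obtain the linear program, and Sections \ref{sec:plan} and \ref{sec:backbone} round it to a plan and a backbone. Section \ref{sec:conclusion} lists open questions. Two routine lemmas are proved in Appendix \ref{app:omitted}, and Result 2 in Appendix \ref{app:applications}.

\section{Related Work}\label{sec:related}

The closest results are those of \cite{AFHKRS05} and \cite{KP09} discussed above. The former relies on the tree embeddings of \cite{FRT04}. The latter also treats bounded diameter and range assignment, with ratios that are constant for a fixed hop bound.

More is known for special metrics. In the Euclidean plane, Laue and Matijevi\'c \cite{LM08} give an approximation scheme for fixed $k$, and \cite{FW21} improve its running time to $n^{O_\varepsilon(\log k)}$. B\"ohm et al.\ \cite{BHMNS22} solve the problem exactly in polynomial time on path metrics, and in time $n^{O(k)}$ for bounded treewidth. Carmi, Chaitman-Yerushalmi, and Trabelsi \cite{CCT18} obtain ratio $3+\varepsilon$ for range assignment in the plane by way of a multi-sink problem, and our reduction for range assignment is of the same kind. Dinitz, Elkin, and Solomon \cite{DES08} study how heavy a shallow tree must be compared with the unconstrained MST.

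For costs that are not metric, an $o(\log n)$-approximation is NP-hard even with a constant number of extra hops \cite{BHMNS22}. Hop-constrained tree embeddings \cite{HHZ21,Fil21,FZ26} apply to such costs, and lose polylogarithmic factors in both cost and hops.

The paper \cite{GMS22} concerns fair facility location and does not consider hop constraints. We borrow its ideas but none of its theorems. We also use three classical tools: filtering and sampling for facility location \cite{LV92,STA97,CS03}, the breakpoints of shallow-light trees \cite{ABP90,KRY95}, and the reduction of a sample space by linear programming \cite{KM94}.

\section{Preliminaries}\label{sec:prelim}

We write $B(x,\rho)$ for the closed ball, $(s)_+=\max\{s,0\}$, $w(A)=\sum_{u\in A}w(u)$ for a function $w$ on points, and $d(E)$ for the total length of a set of edges. A function $r$ is \emph{Lipschitz} if $|r(u)-r(v)|\le d(u,v)$ for all $u,v$. All finite input numbers are rational.

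\begin{definition}[Hop-Constrained Facility Location (HFL)]
We are given a metric space $(X,d)$, opening costs $c:X\to[0,\infty]$, clients $C\subseteq X$, and an integer $k_x\ge0$ for each $x\in C$. A solution is a rooted forest on a set $V$ with $C\subseteq V\subseteq X$, in which each client $x$ has depth at most $k_x$. Its cost is the opening cost of its roots plus the total length of its edges. The minimum cost is $\OPT$.
\end{definition}

The $k$-hop Steiner tree problem is the case where one point has opening cost $0$ and all others have cost $\infty$. We assume $n\ge2$, $C\neq\emptyset$, $\OPT<\infty$, and $k:=\max_x k_x\le n$. Fix the constants
\[
\Gamma=8^8,\qquad M=2^{14},\qquad K=(8\Gamma+1)M .
\]
Scale $d$ and $c$ by a common factor so that distinct points are at distance more than $M$. Let $\lambda_i=8^i$, and let $L$ be the least integer such that $\lambda_L$ exceeds the diameter of $X$. Then $L$ is polynomial in the input size.

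We describe solutions through ranges. Given an open set $O\subseteq X$ and a nonnegative \emph{range} for each point, draw an arc from $u$ to every point whose distance from $u$ is at most the range of $u$. Let $\dep(u)$ be the least number of arcs on a path from $u$ to $O$. A breadth-first forest uses at most one arc out of each point, which gives:

\begin{fact}\label{fact:range}
If $\dep(x)\le k_x$ for all $x\in C$, then we can find in polynomial time an HFL solution whose cost is at most $c(O)$ plus the sum of the ranges.
\end{fact}

Next we define the two objects that our algorithm builds. In the first, $r_t(x)$ should be read as a promise that some point of depth $t$ lies within distance $O(r_t(x))$ of $x$. The promise improves by a factor $\Gamma$ per level for free, and any further improvement must be paid for.

\begin{definition}[Plans]
A plan consists of sets $F_t\subseteq X$ and Lipschitz functions $r_t:X\to[0,\lambda_L]$ for $0\le t\le k$, such that for all $x\in X$:
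\begin{enumerate}
\item $d(x,F_0)\le 3r_0(x)$, and
\item for $t\ge1$ we have $r_t(x)\le r_{t-1}(x)/\Gamma$, and if this inequality is strict then $d(x,F_t)\le 3r_t(x)$.
\end{enumerate}
Its cost is $c(F_0)+\sum_{t\ge1}\sum_{u\in F_t}r_{t-1}(u)$. A \emph{partial plan} is defined in the same way up to some level $t$.
\end{definition}

\begin{definition}[Backbones]
A backbone consists of sets $\emptyset\ne S_L\subseteq\dots\subseteq S_0\subseteq X$ with $C\subseteq S_0$, and for each $a<L$ a set $E_a$ of edges on $S_a$ that connects every point of $S_a$ to some point of $S_{a+1}$. Its cost is
\[
c(S_L)+\sum_{a<L}\big(d(E_a)+\lambda_a|S_a\setminus S_{a+1}|\big).
\]
The \emph{excess} of a client $x$ is $\ex(x)=\sum_{a<L}\big(d(x,S_a)/\lambda_a-128\big)_+$. We set $S_a=S_L$ for $a>L$.
\end{definition}

\section{Reduction to Plans and Backbones}\label{sec:reduction}

In this section, we state what can be computed and show that it suffices for Result 1. The following theorem is proved in Sections \ref{sec:lp}--\ref{sec:backbone}.

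\begin{theorem}\label{thm:parts}
There is a deterministic polynomial-time algorithm that, given an HFL instance, finds integers $0\le s_x\le k_x$ for $x\in C$, together with
\begin{enumerate}
\item (Algorithm \textsc{LevelPortfolio}) a plan of cost $O(\OPT)$ with $r_{k_x-s_x}(x)\le1$ for all $x\in C$,
\item (Algorithm \textsc{GrowBackbone}) a backbone of cost $O(\OPT)$ with $\ex(x)\le128\,s_x$ for all $x\in C$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $O(1)$-approximation for HFL.
\end{theorem}

The rest of this section proves Theorem \ref{thm:main} from Theorem \ref{thm:parts}.

\subsection{Assigning Ranges}

We turn the backbone into ranges by the breakpoint technique of \cite{ABP90,KRY95}. The proof is in Appendix \ref{app:omitted}.

\begin{lemma}\label{lem:shortcut}
For each $a<L$, we can give each point of $S_a\setminus S_{a+1}$ a range of at least $K\lambda_a$, with total at most $K\lambda_a|S_a\setminus S_{a+1}|+4d(E_a)$, so that the following holds. Each $v\in S_a$, with $D=d(v,S_{a+1})$, reaches some $w\in S_{a+1}$ with $d(v,w)\le3D$ using at most $2+2D/(K\lambda_a)$ arcs.
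\end{lemma}

Open $O=F_0\cup S_L$ and assign the ranges of Lemma \ref{lem:shortcut}. Then, for each $t\ge1$ and $u\in F_t$, add $Kr_{t-1}(u)$ to the range of $u$. The opening cost and the ranges sum to $O(\OPT)$. By Fact \ref{fact:range}, it remains to show that $\dep(x)\le k_x$ for every client $x$.

\subsection{Counting Hops}

Fix a client $x$, and let $H(R)=\min_{v\in B(x,R)}\dep(v)$. We first bound how far a walk up the backbone drifts from $x$. Let $m_a=d(x,S_a)/\lambda_a$, so that $m_0=0$ and $m_a<1$ for $a\ge L$. Define
\[
q_0=0,\qquad q_{a+1}=q_a/2+3m_{a+1},\qquad N_a=2+6q_{a+1}/K,\qquad A_a=S_a\cap B(x,q_a\lambda_a).
\]
Each $A_a$ is nonempty since $q_a\ge m_a$. For $v\in A_a$ we have $D=d(v,S_{a+1})\le(q_a+8m_{a+1})\lambda_a$. Hence $D\le3q_{a+1}\lambda_a$ and $q_a\lambda_a+3D\le q_{a+1}\lambda_{a+1}$. By Lemma \ref{lem:shortcut} (and trivially for $a\ge L$),
\begin{equation}\label{eq:climb}
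\text{every point of $A_a$ reaches a point of $A_{a+1}$ using at most $N_a$ arcs.}
\end{equation}
Call an index $a$ \emph{calm} if $q_a\le M$. The index $0$ is calm, and so are all large indices. Call $a$ \emph{rough} if at least one of $a$ and $a+1$ is not calm.

\begin{claim}\label{clm:rough}
$\sum_{a\ \mathrm{rough}}N_a\le s_x$.
\end{claim}

\begin{proof}
Let $\varepsilon_0=0$ and $\varepsilon_{a+1}=\varepsilon_a/2+3(m_{a+1}-128)_+$. By induction $q_a\le768+\varepsilon_a$, and $\sum_a\varepsilon_a\le6\,\ex(x)\le768s_x$. If $a$ is rough, then $q_{a+1}>M/2$, because $q_{a+1}\ge q_a/2$. Thus $q_{a+1}\le2\varepsilon_{a+1}$ and $N_a\le10q_{a+1}/M\le20\varepsilon_{a+1}/M$. The claim follows since $20\cdot768\le M$.
\end{proof}

For $R\ge M$, let $\alpha(R)$ be the largest calm index $\alpha$ with $M\lambda_\alpha\le R$. Let $T(R)$ be the sum of $N_a$ over the rough indices $a\ge\alpha(R)$. Then $T$ is nonincreasing and $0\le T\le s_x$. The next claim realizes a free step of the plan.

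\begin{claim}\label{clm:free}
For every $R\ge M$ there is $R'\ge\Gamma R$ with $H(R)-T(R)\le1+H(R')-T(R')$.
\end{claim}

\begin{proof}
Choose $i$ with $M\lambda_i\le R<M\lambda_{i+1}$. Let $\alpha=\alpha(R)\le i$, let $\alpha'$ be the smallest calm index with $\alpha'\ge i$, and put $R'=8\Gamma M\lambda_{\alpha'}\ge\Gamma R$. Either $\alpha=i=\alpha'$, or $\alpha<i<\alpha'$ and no index strictly between $\alpha$ and $\alpha'$ is calm. In both cases every $a$ with $\alpha\le a<\alpha'$ is rough. Since $\alpha(R')\ge\alpha'$, we get $\sum_{\alpha\le a<\alpha'}N_a\le T(R)-T(R')$.

By \eqref{eq:climb}, a point of $A_\alpha\subseteq B(x,R)$ reaches some $w\in A_{\alpha'}$ using at most this many arcs. Either $w\in O$, or the range of $w$ is at least $K\lambda_{\alpha'}=M\lambda_{\alpha'}+R'\ge d(w,x)+R'$. In both cases $\dep(w)\le1+H(R')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
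We trace $x$ through the plan. Let $t^*=k_x-s_x$ and $x_{t^*}=x$, and write $\rho_t=r_t(x_t)$. For $t=t^*,\dots,1$, call step $t$ \emph{free} if $\rho_t=r_{t-1}(x_t)/\Gamma$, and in that case let $x_{t-1}=x_t$. Otherwise call it \emph{paid}, and choose $x_{t-1}\in F_t$ with $d(x_t,x_{t-1})\le3\rho_t$. Since $r_{t-1}$ is Lipschitz, we have $\rho_{t-1}\ge(\Gamma-3)\rho_t\ge4\rho_t$ in both cases. By downward induction, $d(x,x_t)\le\rho_t$ and $d(x,x_{t-1})\le4\rho_t$.

We prove by induction on $t\le t^*$ that
\[
H(R)\le t+T(R)\qquad\text{for all } R\ge M\max\{1,\rho_t\}.
\]
For $t=0$ we have $d(x,F_0)\le4\rho_0\le R$, so $H(R)=0$. Now let $t\ge1$.

\textbf{Case I}: step $t$ is free. The radius $R'$ of Claim \ref{clm:free} satisfies $R'\ge\Gamma R\ge M\max\{1,\rho_{t-1}\}$. Hence $H(R)-T(R)\le1+(t-1)$.

\textbf{Case II}: step $t$ is paid. Let $R'=M\rho_{t-1}$. If $R\ge R'$, the induction hypothesis applies to $R$ itself. Otherwise it applies to $R'$. The point $x_{t-1}$ lies in $B(x,R)$ and has range at least $K\rho_{t-1}\ge2R'$, so it has an arc to every point of $B(x,R')$. Hence $H(R)\le1+H(R')\le t+T(R')\le t+T(R)$.

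Finally, $\rho_{t^*}\le1$ and $B(x,M)=\{x\}$. Therefore $\dep(x)=H(M)\le t^*+s_x=k_x$.
\end{proof}

\section{A Relaxation from Discounted Lookahead}\label{sec:lp}

In this section, we apply lookahead to an optimal solution, record what it reveals as linear constraints, and choose the numbers $s_x$.

\subsection{Lookahead in an Optimal Solution}

Fix an optimal forest, with vertex set $V^*$ and depth function $h$. For a non-root $u\in V^*$, let $\ell(u)$ be the distance from $u$ to its parent. For $x\in X$ and $0\le i\le L$, let
\[
\psi_i(x)=\min_{v\in V^*}\big(h(v)+d(x,v)/\lambda_i\big),
\]
and let $v_i(x)$ attain the minimum. Then $\lambda_i\psi_i$ is Lipschitz, $\psi_i(x)$ is nonincreasing in $i$, and $0\le\psi_L(x)<1$. Define
\[
\delta_i(x)=\psi_i(x)-\psi_{i+1}(x),\qquad
\sigma_i(x)=\sum_{i\le j<L}(\delta_j(x)-2)_+,\qquad
g_i(x)=\lfloor\psi_i(x)\rfloor-\lfloor\sigma_i(x)\rfloor .
\]
Here $\sigma_i$ counts the hops reserved for the backbone, and $g_i$ counts those left for the plan. Let $\tau(s)=(s-4)_+/2$. For a non-root $u\in V^*$, let
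\[
\Lambda(u)=\{h(u)-\lfloor s\rfloor:\ |s-\sigma_0(u)|\le3/2\},
\]
which is a set of four integers.

\begin{lemma}\label{lem:lookahead}
The following hold for every $x\in X$.
\begin{enumerate}
\item $g_0(x)\ge\dots\ge g_L(x)=0$. If $g_i(x)=0$, then $B(x,\lambda_i)$ contains a root.
\item If $i<j$ and $g_i(x)=g_j(x)=t\ge1$, then $B(x,\lambda_i)$ contains a non-root $u\in V^*$ with $\ell(u)\ge\lambda_j/2$ and $t\in\Lambda(u)$.
\item $\sum_{i<L}\tau\big(d(x,v_i(x))/\lambda_i\big)\le\lfloor\sigma_0(x)\rfloor$.
\item If $v_i(x)\in B(x,\rho/2)$ and $B(x,\rho)$ contains no root, then the sum of $\min\{\ell(u),\rho\}$ over all $u\in V^*\cap B(x,\rho)$ with $\ell(u)\ge\lambda_i/2$ is at least $\rho/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the argument $x$ where possible.

(1) If $\delta_i\le2$, then $\sigma_i=\sigma_{i+1}$ and $g_i-g_{i+1}=\lfloor\psi_i\rfloor-\lfloor\psi_{i+1}\rfloor\ge0$. If $\delta_i>2$, then $g_i-g_{i+1}>(\delta_i-1)-(\delta_i-2+1)=0$. So $g_i$ is nonincreasing in $i$, and $g_i=g_j$ implies $\lfloor\psi_i\rfloor=\lfloor\psi_j\rfloor$. Clearly $g_L=0$. If $g_i=0$, we conclude that $\psi_i<1$, so $v_i$ is a root within distance $\lambda_i$.

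(2) Let $u=v_i$ and $s=d(x,u)/\lambda_i$. Then
\[
h(u)+\lfloor s\rfloor=\lfloor\psi_i\rfloor=\lfloor\psi_j\rfloor\le h(u)+\lfloor s/8\rfloor ,
\]
which forces $s<1$. Thus $\lfloor\psi_j\rfloor=h(u)$ and $t=h(u)-\lfloor\sigma_i(x)\rfloor$. In particular $h(u)\ge1$. The parent $u'$ of $u$ satisfies $h(u)-1+d(x,u')/\lambda_j\ge\psi_j\ge h(u)$. Hence $d(x,u')\ge\lambda_j$ and $\ell(u)\ge\lambda_j-\lambda_i\ge\lambda_j/2$.

Next, $h(u)\ge\psi_0(u)\ge\psi_i(u)\ge\psi_i(x)-s=h(u)$. So $\delta_m(u)=0$ for $m<i$, and $\sigma_i(u)=\sigma_0(u)$. The Lipschitz property gives
\[
|\sigma_i(x)-\sigma_i(u)|\le\sum_{m\ge i}\lambda_i\Big(\frac1{\lambda_m}+\frac1{\lambda_{m+1}}\Big)=\frac97 .
\]
Therefore $t\in\Lambda(u)$.

(3) Let $s=d(x,v_i)/\lambda_i$. Using $v_i$ as a candidate in $\psi_{i+1}$ gives $\delta_i\ge7s/8$. If $s>4$, then $\delta_i-2\ge1+\tau(s)$. So the sum in the statement is either $0$ or at most $\sigma_0-1$.

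(4) Follow the forest from $v_i$ toward its root, up to the first vertex $v'$ outside $B(x,\rho)$. Suppose this path has $N$ edges and length $W$. Since $h(v')=h(v_i)-N$, the choice of $v_i$ gives $d(x,v')-d(x,v_i)\ge N\lambda_i$. Hence $W\ge\max\{N\lambda_i,\rho/2\}$. Edges shorter than $\lambda_i/2$ contribute at most $W/2$, so the others contribute at least $\rho/4$. This remains true when each length is truncated at $\rho$.
\end{proof}

\subsection{The Linear Program}

All variables are nonnegative. We list them with the conditions that they indicate in the optimal forest. The points $u,v$ range over $X$, and the scales $i,j$ over $\{0,\dots,L\}$.

\begin{center}
\small
\begin{tabular}{|l|l|l|}
\hline
Variable & Indices & Intended to be $1$ when\\ \hline
$y_0(u)$ & fixed to $0$ if $c(u)=\infty$ & $u$ is a root\\
$y_t(u,j)$ & $1\le t\le k$ & $u\in V^*$ is a non-root, $t\in\Lambda(u)$, and $\ell(u)\ge\lambda_j/2$\\
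$z(u,v)$ & $u\ne v$ & $v$ is the parent of $u$\\
$p_t(x,i)$ & $x\in X$, $0\le t\le k$ & $g_i(x)\le t$\\
$f(x,b)$ & $x\in C$, $0\le b\le k_x$ & $\lfloor\sigma_0(x)\rfloor=b$\\
$e(x,b,i,v)$ & $x\in C$, $0\le b\le k_x$, $i<L$ & $\lfloor\sigma_0(x)\rfloor=b$ and $v_i(x)=v$\\ \hline
\end{tabular}
\end{center}

Write $e_i(x,\rho)=\sum_b\sum_{v\in B(x,\rho)}e(x,b,i,v)$. We minimize
\[
\sum_u c(u)y_0(u)+\sum_{t\ge1}\sum_{u,j}\lambda_j\,y_t(u,j)+\sum_{u,v}d(u,v)z(u,v)
\]
subject to the following constraints, for all admissible indices:
\begin{gather}
y_0(X)\ge1,\qquad p_0(x,i)\le y_0(B(x,\lambda_i)),\label{lp:root}\\
p_t(x,i)\le p_{t-1}(x,j)+\sum_{u\in B(x,\lambda_i)}y_t(u,j)\qquad(t\ge1,\ i<j),\label{lp:level}\\
\sum_b f(x,b)=1,\qquad \sum_v e(x,b,i,v)=f(x,b),\label{lp:dist}\\
\sum_{b'\ge b}f(x,b')\le p_{k_x-b}(x,0),\label{lp:split}\\
\sum_{i,v}\tau\big(d(x,v)/\lambda_i\big)\,e(x,b,i,v)\le b\,f(x,b),\label{lp:reserve}\\
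\sum_{u\in B(x,\rho)}\ \sum_{v:\,d(u,v)\ge\lambda_i/2}\min\{d(u,v),\rho\}\,z(u,v)\ \ge\ \frac\rho4\Big(e_i(x,\rho/2)-y_0(B(x,\rho))\Big).\label{lp:length}
\end{gather}
In \eqref{lp:length}, $\rho$ ranges over $\{d(x,x')/16:x'\ne x\}$. The program has polynomial size. Let $\LP$ be its optimal value.

\begin{lemma}\label{lem:lp}
$\LP\le11\,\OPT$.
\end{lemma}

\begin{proof}
Use the values in the table. For a client $x$ we have $g_0(x)+\lfloor\sigma_0(x)\rfloor\le\psi_0(x)\le h(x)\le k_x$ and $g_0(x)\ge0$. This gives \eqref{lp:dist} and \eqref{lp:split}. Parts 1, 3, and 4 of Lemma \ref{lem:lookahead} give \eqref{lp:root}, \eqref{lp:reserve}, and \eqref{lp:length}. If $p_t(x,i)=1$ and $p_{t-1}(x,j)=0$, then $t\ge g_i(x)\ge g_j(x)\ge t$, so part 2 gives \eqref{lp:level}. A root $u$ contributes $c(u)$ to the objective. A non-root $u$ contributes at most $4\cdot\frac87\cdot2\ell(u)+\ell(u)\le11\ell(u)$.
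\end{proof}

\subsection{Splitting the Hop Bounds}

From now on, fix an optimal solution of the program. For $x\in C$ and $i<L$, let $D_i(x)$ be the least $\rho\ge0$ with $e_i(x,\rho)\ge1/4$. Define
\[
\Theta(x)=\sum_{i<L}\tau\big(D_i(x)/\lambda_i\big),\qquad s_x=\lceil\Theta(x)/2\rceil .
\]

\begin{lemma}\label{lem:split}
Every client $x$ satisfies $s_x\le k_x$ and $p_{k_x-s_x}(x,0)\ge1/2$.
\end{lemma}

\begin{proof}
By \eqref{lp:split}, it suffices to show that $\beta:=\sum_{b\ge s_x}f(x,b)$ is at least $1/2$. This is clear if $\Theta=\Theta(x)$ is zero. Otherwise, \eqref{lp:dist} and \eqref{lp:reserve} give, for each $b$,
\[
\sum_{i,v}\tau\Big(\frac{\min\{d(x,v),D_i(x)\}}{\lambda_i}\Big)e(x,b,i,v)\le\min\{b,\Theta\}\,f(x,b).
\]
Sum over $b$. For each $i$, the points $v$ with $d(x,v)\ge D_i(x)$ carry mass at least $3/4$, so the left side is at least $3\Theta/4$. The right side is at most $\beta\Theta+(1-\beta)\Theta/2$. Hence $\beta\ge1/2$.
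\end{proof}

\section{\textsc{LevelPortfolio} Algorithm}\label{sec:plan}

In this section, we prove part 1 of Theorem \ref{thm:parts}. Let $\bar y=2y$ and $\bar p=\min\{1,2p\}$. These still satisfy \eqref{lp:root} and \eqref{lp:level}. By Lemma \ref{lem:split}, $\bar p_{k_x-s_x}(x,0)=1$ for every client $x$.

\subsection{Algorithm Idea}

The portfolio at level $t$ is an explicitly listed distribution over partial plans. We maintain the invariant
\begin{equation}\label{eq:invariant}
\Pr[r_t(x)\le\lambda_i]\ge\bar p_t(x,i)\qquad\text{for all }x\in X,\ 0\le i\le L .
\end{equation}
We keep the list short as in \cite{KM94}, by passing to a basic optimal solution of a linear program with a $0/1$ constraint matrix:

\begin{fact}[Pruning]\label{fact:prune}
Suppose an explicitly listed distribution, whose outcomes have costs, satisfies given lower bounds on the probabilities of $N$ events. In polynomial time we can find a distribution on at most $N+1$ of its outcomes that satisfies the same bounds and has no larger expected cost. The bit length of the new probabilities is polynomial in $N$ and the bit length of the bounds.
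\end{fact}

Each partial plan is extended using the next lemma. It combines filtering and sampling \cite{STA97,CS03} and is proved in Appendix \ref{app:omitted}.

\begin{lemma}\label{lem:onelevel}
Let $w\ge0$ be weights on $X$, and let $\pi\ge0$ be prices that are finite on the support of $w$. In polynomial time we can list a distribution over pairs $(F,m)$, where $F\subseteq X$, and $m$ is either identically $\infty$ or a Lipschitz function whose values are distances of $X$, such that for all $x\in X$:
\begin{enumerate}
\item in every outcome, $d(x,F)\le3m(x)$, and $m(x)\le\rho$ whenever $w(B(x,\rho))\ge1/2$;
\item $\Pr[m(x)\le\lambda_i]\ge\min\{1,w(B(x,\lambda_i))\}$ for $0\le i\le L$.
\end{enumerate}
Moreover, $\E[\pi(F)]\le4\sum_u\pi(u)w(u)$.
\end{lemma}

The main issue is the choice of weights. The mass $\bar y_t(u,j)$ pays for an edge of length about $\lambda_j$. We spend all of it on those partial plans in which $r_{t-1}(u)$ is of this order. Given the portfolio at level $t-1$, define the random variables and events
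\[
J(u)=\min\{j\ge0:r_{t-1}(u)\le\lambda_j\},\qquad W_{u,j}=\{j+2\le J(u)\le j+6\},
\]
and the random weights
\begin{equation}\label{eq:weights}
w(u)=\sum_{j:\ \Pr[W_{u,j}]>0}\bar y_t(u,j)\,\frac{\mathbf 1[W_{u,j}]}{\Pr[W_{u,j}]} .
\end{equation}

\begin{algorithm}[t]
\caption{\textsc{LevelPortfolio}$(\bar y,\bar p)$}
apply Lemma \ref{lem:onelevel} with $w=\bar y_0$ and $\pi=c$, and set $(F_0,r_0)=(F,m)$ in each outcome\;
\For{$t=1$ to $k$}{
  \For{each partial plan in the portfolio at level $t-1$}{
    apply Lemma \ref{lem:onelevel} with the weights \eqref{eq:weights} and $\pi=r_{t-1}$\;
    branch on the outcome $(F,m)$, setting $F_t=F$ and $r_t=\min\{r_{t-1}/\Gamma,\,m\}$\;
  }
  prune the resulting distribution by Fact \ref{fact:prune}, preserving \eqref{eq:invariant}\;
}
\Return the cheapest plan in the portfolio\;
\end{algorithm}

\subsection{Algorithm Analysis}

Outcomes of probability zero are always discarded. By \eqref{lp:root} and Lemma \ref{lem:onelevel}, $r_0$ is finite and \eqref{eq:invariant} holds at level $0$. Every outcome at every level is a partial plan, by construction.

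\begin{lemma}\label{lem:noloss}
If \eqref{eq:invariant} holds at level $t-1$, then it holds at level $t$ before pruning.
\end{lemma}

\begin{proof}
Fix $x$ and $i$. Write
\[
B=B(x,\lambda_i),\quad p=\bar p_t(x,i),\quad J=J(x),\quad P_j=\Pr[J\le j],\quad Y_j=\sum_{u\in B}\bar y_t(u,j).
\]
By \eqref{lp:level} and the invariant at level $t-1$,
\begin{equation}\label{eq:Y}
Y_j\ge p-P_j\qquad\text{for } i<j\le L .
\end{equation}
Let $\zeta$ be the probability that $r_t(x)\le\lambda_i$, conditioned on the partial plan at level $t-1$. We must show that $\E[\zeta]\ge p$. Lemma \ref{lem:onelevel} gives $\zeta\ge\min\{1,w(B)\}$. Also $\zeta=1$ when $J\le i+8$, since $\Gamma=8^8$. Let $m\le L$ be the least index with $P_m\ge p$. If $m\le i+8$ we are done, so assume $m\ge i+9$.

For $u\in B$ we have $|r_{t-1}(u)-r_{t-1}(x)|\le\lambda_i$. So if either of $J(u)$ and $J$ is at least $i+2$, they differ by at most $1$. Hence for $u\in B$ and $j>i$,
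\begin{equation}\label{eq:sandwich}
\{j+3\le J\le j+5\}\ \subseteq\ W_{u,j}\ \subseteq\ \{j+1\le J\le j+7\}.
\end{equation}

\textbf{Outcomes with $J\le m-3$.} Let $i<j\le m-8$. By \eqref{eq:sandwich} and \eqref{eq:Y}, each $u\in B$ has
\[
\Pr[W_{u,j}]\le P_{m-1}-P_j<p-P_j\le Y_j .
\]
When $j+3\le J\le j+5$, all the events $W_{u,j}$ with $u\in B$ occur, so $w(B)\ge1$. As $j$ varies, this covers $i+4\le J\le m-3$. Thus $\zeta=1$ whenever $J\le m-3$, and these outcomes contribute $P_{m-3}$ to $\E[\zeta]$.

\textbf{Outcomes with $J\ge m-2$.} We show that these contribute at least $\varepsilon:=p-P_{m-3}>0$. Take $j=m-5$ and $\eta=P_{m-3}-P_{m-5}$, so that $Y_j\ge\varepsilon+\eta$ by \eqref{eq:Y}. For $u\in B$, let $Q_u=\Pr[W_{u,j}\text{ and }J\ge m-2]$. The two inclusions in \eqref{eq:sandwich} give
\[
Q_u\ge P_m-P_{m-3}\ge\varepsilon\qquad\text{and}\qquad\Pr[W_{u,j}]\le Q_u+\eta .
\]
By concavity of $\min\{1,\cdot\}$,
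\[
\zeta\ge\sum_{u\in B}\frac{\bar y_t(u,j)}{Y_j}\,\min\Big\{1,\ \frac{Y_j\,\mathbf 1[W_{u,j}]}{\Pr[W_{u,j}]}\Big\}.
\]
Therefore
\[
\E\big[\zeta\cdot\mathbf 1[J\ge m-2]\big]\ \ge\ \sum_{u\in B}\frac{\bar y_t(u,j)}{Y_j}\cdot Q_u\cdot\frac{\varepsilon+\eta}{Q_u+\eta}\ \ge\ \varepsilon ,
\]
where both steps use $Q_u\ge\varepsilon$. Adding the two contributions gives $\E[\zeta]\ge p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parts}, part 1]
On $W_{u,j}$ we have $r_{t-1}(u)\le8^6\lambda_j$. So level $t\ge1$ adds expected cost at most
\[
4\,\E\Big[\sum_u r_{t-1}(u)w(u)\Big]\le4\cdot8^6\sum_{u,j}\lambda_j\,\bar y_t(u,j).
\]
Level $0$ has expected cost at most $4\sum_uc(u)\bar y_0(u)$, and pruning does not increase the expected cost. Hence the returned plan costs at most $8^7\,\LP=O(\OPT)$.

For a client $x$ and $t=k_x-s_x$, the invariant says that \emph{every} partial plan at level $t$ has $r_t(x)\le1$. The returned plan extends one of these.

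After pruning, the portfolio has at most $n(L+1)+1$ members, and the bit length of their probabilities is bounded in terms of $\bar p$ alone. Each value $r_t(x)$ is a distance of $X$ divided by $\Gamma^s$ for some $s\le k$. So the running time is polynomial.
\end{proof}

\section{\textsc{GrowBackbone} Algorithm}\label{sec:backbone}

In this section, we prove part 2 of Theorem \ref{thm:parts}.

\subsection{Algorithm Idea}

We start from two cheap objects. The first is a rooted forest $\cM$ that contains all clients, ignores the hop bounds, and costs at most $2\,\OPT$ including the opening cost of its roots. To find it, join a new vertex to each $u$ by an edge of length $c(u)$, and run the classical $2$-approximation for Steiner tree \cite[Chapter 3]{Vaz01} on $C$ and the new vertex. Let $\mu(u)$ be the distance from a non-root $u$ to its parent in $\cM$.

The second is the cheapest set $F$ given by Lemma \ref{lem:onelevel} with $w=4y_0$ and $\pi=c$. It satisfies $c(F)\le16\,\LP$, and
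\begin{equation}\label{eq:near}
d(x,F)\le3\rho\qquad\text{whenever } y_0(B(x,\rho))\ge1/8 .
\end{equation}

The algorithm works from coarse scales to fine ones. When a client is too far from the current backbone, constraint \eqref{lp:length} shows that the program has paid for long edges near it. We then add a net of the client's whole neighborhood, so that later additions in this region are at much smaller scales and do not charge those edges much more.

\begin{algorithm}[t]
\caption{\textsc{GrowBackbone}$(\cM,F,D)$}
let $S=S_L$ consist of $F$ and the roots of $\cM$, and let all $E_a$ be empty\;
\For{$a=L-1$ down to $1$}{
  \While{some client $x$ has $\rho:=d(x,S)/16\ \ge\ \max\{2D_a(x),\,8\lambda_a\}$}{
    from each client in $B(x,2\rho)$, follow $\cM$ toward the root, stopping just before the first vertex outside $B(x,3\rho)$; let $U$ be the set of visited vertices\;
    let $Z\ni x$ be a maximal subset of $U$ with pairwise distances at least $\lambda_a$\;
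    add to $E_a$ a minimum spanning tree of $Z$ and a shortest edge from $x$ to $S$\;
    $S\gets S\cup Z$\;
  }
  $S_a\gets S$\;
}
let $S_0$ consist of $S_1$ and the vertices of $\cM$, and let $E_0$ be the edges of $\cM$\;
\Return the sets $S_a$ and $E_a$\;
\end{algorithm}

\subsection{Algorithm Analysis}

Call an iteration of the while loop a \emph{phase}. We write $(a,x,\rho,U,Z)$ for the data of a phase $P$, adding primes or subscripts as needed. The roots of $\cM$ lie in $S$, at distance at least $16\rho$ from $x$, so $U$ is well defined. After the phase, every point of $U$ is within distance $\lambda_a$ of $S$. Each phase adds a new client to $S$, so there are at most $n$ phases.

The output is a backbone. For $1\le a<L$, the stopping condition gives $d(x,S_a)/\lambda_a\le\max\{32D_a(x)/\lambda_a,128\}$ for every client $x$, and $d(x,S_0)=0$. Hence
\[
\ex(x)\le64\,\Theta(x)\le128\,s_x .
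\]
It remains to bound the cost. The \emph{moats} of a phase are the disjoint balls $B(v,\lambda_a/4)$ for $v\in Z$. They lie inside $B(x,4\rho)$.

\begin{claim}\label{clm:nest}
Let phase $P'$ come after phase $P$. If $B(x',\rho')$ meets $B(x,\rho)$, or $U'$ meets $U$, then $\rho'\le\lambda_a/13$. If $B(x',4\rho')$ meets a moat of $P$, then $\rho'\le\lambda_a/48$.
\end{claim}

\begin{proof}
We have $16\rho'\le d(x',Z)$. In the first case, $16\rho'\le d(x',x)\le\rho+\rho'$. So the client $x'$ lies in $B(x,2\rho)$, hence in $U$, and $16\rho'\le\lambda_a$. In the second case $16\rho'\le3\rho'+\lambda_a$. In the third case $16\rho'\le4\rho'+\lambda_a/4$.
\end{proof}

Fix a point $u$. Let $\mathcal P$ be the phases with $u\in B(x,\rho)$, or the phases with $u\in U$, or the phases with $u$ in a moat. By Claim \ref{clm:nest}, consecutive phases of $\mathcal P$ satisfy $\rho'\le\lambda_a/13\le\rho/104$. Therefore, for every $\ell>0$,
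\begin{equation}\label{eq:geometric}
\sum_{P\in\mathcal P:\ \lambda_{a_P}\le2\ell}\min\{\ell,\rho_P\}\ \le\ \ell+\frac{2\ell}{13}\sum_{s\ge0}104^{-s}\ \le\ 2\ell .
\end{equation}
We now bound the radii, the number of new points, and the edge lengths, in this order.

\begin{lemma}\label{lem:radii}
$\sum_P\rho_P\le64\,\LP$.
\end{lemma}

\begin{proof}
In a phase, $e_a(x,\rho/2)\ge1/4$ since $\rho/2\ge D_a(x)$. Also $y_0(B(x,\rho))<1/8$ by \eqref{eq:near}, since $d(x,F)\ge16\rho$. So constraint \eqref{lp:length} for $x$, $a$, and $\rho$ has right side at least $\rho/32$. Add these constraints over all phases. By \eqref{eq:geometric}, the total coefficient of $z(u,v)$ is at most $2d(u,v)$.
\end{proof}

\begin{lemma}\label{lem:points}
$\sum_P\lambda_{a_P}|Z_P|\le12\,d(\cM)+40\sum_P\rho_P$.
\end{lemma}

\begin{proof}
Say that a phase $P'$ \emph{swallows} a non-root $u$ of $\cM$ if $u\in B(x',4\rho')$ and $\mu(u)\le\rho'$.

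Consider the moat around $v\in Z$ in a phase $P$. Follow $\cM$ from $v$ toward the root until the path first leaves the moat. For each vertex $u$ visited inside the moat, do the following. If a phase after $P$ swallows $u$, \emph{assign} the first such phase to this moat. Otherwise, \emph{charge} $\min\{\mu(u),\lambda_a\}$ to $u$.

Each edge of the path spans an interval of distances from $v$, and these intervals cover $[0,\lambda_a/4]$. The parent edges of all vertices swallowed by $P'$ have their endpoints in $B(x',5\rho')$, so together they cover length at most $10\rho'$. Hence
\begin{equation}\label{eq:moat}
\lambda_a/4\ \le\ (\text{charges made by this moat})+10\sum_{P'\text{ assigned to this moat}}\rho_{P'} .
\end{equation}

\emph{Each phase is assigned to at most one moat.} Suppose $P'$ is assigned to the moat around $v$ in phase $P$. By Claim \ref{clm:nest}, $\rho'\le\lambda_a/48$, so $B(x',4\rho')\subseteq B(v,\lambda_a/2)$. This ball meets no other moat of $P$. It also lies in $B(x,4\rho)$, and $\rho'\le\rho$, so $P$ swallows every vertex that $P'$ swallows. Thus $P'$ cannot be assigned to a moat of a phase before $P$.

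\emph{Each $u$ is charged at most $3\mu(u)$.} Consider the phases with $u$ in a moat. Those with $\rho\ge\mu(u)$ swallow $u$, so only the last of them can charge $u$, and it charges at most $\mu(u)$. Those with $\rho<\mu(u)$ charge at most $2\mu(u)$ in total, by \eqref{eq:geometric}.

Summing \eqref{eq:moat} over all moats proves the lemma.
\end{proof}

\begin{lemma}\label{lem:edges}
In a phase $P$, let $A_P=\sum_{u\in U:\,\mu(u)\ge\lambda_a}\min\{\mu(u),\rho\}$. The minimum spanning tree of $Z$ has length $O(\lambda_a|Z|+A_P)$. Moreover, $\sum_PA_P\le2\,d(\cM)$.
\end{lemma}

\begin{proof}
The second statement follows from \eqref{eq:geometric}. For the first, let $\phi(u)$ be a nearest point of $Z$ to $u\in U$. Form a graph on $Z$ by joining $\phi(u)$ and $\phi(u')$ whenever $u$ and its parent $u'$ both lie in $U$. This edge has length at most $\mu(u)+2\lambda_a$, and $\mu(u)\le6\rho$. So a maximal spanning forest $\Phi$ of the graph has $d(\Phi)\le3\lambda_a|Z|+18A_P$.

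Each component of $\Phi$ contains the image under $\phi$ of one of the paths that define $U$. Such a path runs from a client $x''\in B(x,2\rho)$ to a vertex $u$ whose parent is outside $B(x,3\rho)$. So either $\mu(u)\ge\rho/2$, and $u$ contributes at least $\rho/2$ to $A_P$, or $d(x'',u)\ge\rho/2$, and the component has length at least $\rho/2-2\lambda_a\ge\rho/4$. Hence there are at most $(2A_P+4d(\Phi))/\rho$ components. They can be joined by edges of length at most $6\rho$ each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parts}, part 2]
We have $c(S_L)\le16\,\LP+2\,\OPT$. Scale $0$ costs at most $2\,d(\cM)$, since every point of $S_0\setminus S_1$ has a parent edge in $\cM$ of length more than $1$. A phase $P$ costs $16\rho_P+O(\lambda_{a_P}|Z_P|+A_P)$. By Lemmas \ref{lem:radii}--\ref{lem:edges}, all phases together cost $O(\LP+d(\cM))$, which is $O(\OPT)$ by Lemma \ref{lem:lp}.
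\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that metric hop-constrained trees can be approximated within an absolute constant, with no extra hops. Discounted lookahead separated the hops that must be counted exactly from those that can be counted approximately, and a portfolio of partial plans kept rounding losses from building up across levels.

Several questions remain. Our constant is far too large for practice, and it would be interesting to obtain a small one. Our relaxation is tailored to the analysis, and we do not know whether the usual layered flow relaxation also has a constant integrality gap in metrics. Finally, our use of the triangle inequality does not extend to squared distances, which model energy in wireless networks. Is a ratio independent of $k$ and $n$ possible there?

\appendix

\section{Omitted Proofs from Sections \ref{sec:reduction} and \ref{sec:plan}}\label{app:omitted}

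\begin{proof}[Proof of Lemma \ref{lem:shortcut}]
Choose a forest in $E_a$ that spans $S_a$ and has exactly one point of $S_{a+1}$ in each tree. List each tree in preorder as $v_0\in S_{a+1},v_1,v_2,\dots$. These lists form paths of total length at most $2d(E_a)$.

On each path, mark $v_0$. Then scan the path, and mark $v_i$ if its distance along the path from the last marked point exceeds $d(v_i,S_{a+1})$. For $i\ge1$, give $v_i$ the range $K\lambda_a+d(v_i,v_{i-1})$, plus $d(v_i,S_{a+1})$ if it is marked. The second terms sum to at most $2d(E_a)$, and so do the third terms.

Let $v\in S_a\setminus S_{a+1}$, and let $v'$ be the last marked point at or before $v$. Their distance along the path is at most $D$. Walk from $v$ back to $v'$, always jumping to the earliest point in range that is not before $v'$. Each jump makes progress. Any two consecutive jumps cover more than $K\lambda_a$ of the path, since otherwise the first jump would have gone further. So there are at most $1+2D/(K\lambda_a)$ jumps. At most one more arc leads from $v'$ to a nearest point $w\in S_{a+1}$. We have $d(v',w)\le2D$, and so $d(v,w)\le3D$. For $v\in S_{a+1}$, take $w=v$.
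\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:onelevel}]
Let $m^\circ(x)$ be the least $\rho$ with $w(B(x,\rho))\ge1/2$. If $w(X)<1/2$, put $m^\circ\equiv\infty$ and $F^\circ=\emptyset$. Otherwise $m^\circ$ is Lipschitz. In that case, scan the balls $B(x,m^\circ(x))$ by increasing radius, and keep each ball that is disjoint from those already kept. Let $F^\circ$ contain a cheapest point of each kept ball. Then $\pi(F^\circ)\le2\sum_u\pi(u)w(u)$. Every scanned ball meets a kept ball of no larger radius, so $d(x,F^\circ)\le3m^\circ(x)$.

Let $F'$ contain each $u$ independently with probability $\nu(u)=\min\{1,2w(u)\}$. Put $F=F^\circ\cup F'$ and $m(x)=\min\{m^\circ(x),d(x,F')\}$. Part 1 and the cost bound follow. For part 2, let $W=w(B(x,\lambda_i))$. If $W\ge1/2$, then $m(x)\le\lambda_i$ always. Otherwise $F'$ meets the ball with probability at least $1-\exp(-2W)\ge W$.

To obtain a short list, decide the points of $F'$ one at a time, each independently of the outcome so far, and apply Fact \ref{fact:prune} after each point. For each ball $B=B(x,\lambda_i)$, preserve the bound $\Pr[F'\cap B\ne\emptyset]\ge1-\prod_u(1-\nu(u))$, where the product is over the points of $B$ decided so far. An independent decision maintains these bounds, and adds $\nu(u)\pi(u)$ to the expected price of $F'$. The argument above used no other property of $F'$.
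\end{proof}

\section{Bounded Diameter and Range Assignment}\label{app:applications}

\begin{theorem}\label{thm:applications}
There are deterministic polynomial-time $O(1)$-approximations for the following problems, where the metric $(X,d)$ and the integer $D\ge2$ are part of the input.
\begin{enumerate}
\item Given $C\subseteq X$, find a shortest tree that contains $C$ and has no path with more than $D$ edges.
\item Find ranges of minimum sum such that every point reaches every other point using at most $D$ arcs.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Assume $|C|\ge2$ and let $k=\lfloor D/2\rfloor$. If $D$ is even, an optimal tree has depth at most $k$ from some vertex. If $D$ is odd, it has an edge $uv$ whose deletion leaves trees of depth at most $k$ rooted at $u$ and $v$. Try every vertex or pair, respectively. Give it opening cost $0$, give all other points cost $\infty$, and apply Theorem \ref{thm:main} with all hop bounds equal to $k$. Delete all vertices of depth more than $k$, none of which is a client. If there are two roots, join them by an edge. The result is a feasible tree, and for the correct guess its cost is within a constant factor of optimal.

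(2) Let $\Delta$ be the diameter of $X$, and let $W$ be the optimal sum of ranges. Consider the HFL instance with $C=X$, all opening costs $\Delta$, and all hop bounds $D-1$. Any solution gives feasible ranges of the same cost: a root gets range $\Delta$, and any other point gets the distance to its parent. So it suffices to show that this instance has $\OPT\le5W$.

Let $d(o_1,o_2)=\Delta$. For $o\in\{o_1,o_2\}$, take a breadth-first tree directed toward $o$ in the arcs of the optimal ranges. Open each child of $o$ whose subtree contains a point at distance at least $\Delta/2$ from $o$. The ranges in such a subtree sum to at least $\Delta/2$, so each of the two trees incurs opening cost at most $2W$. Every point is at distance at least $\Delta/2$ from $o_1$ or from $o_2$, and hence reaches an open point using at most $D-1$ arcs. Fact \ref{fact:range} gives $\OPT\le4W+W$.
\end{proof}

\end{document}
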